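\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{thm}{Theorem}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Newton's Method for Random Polynomials]{Convergence and Running Time of Newton's Method for Gaussian Random Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
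We study Newton's method, without damping or restarts, for a Hermitian Gaussian random polynomial of degree $n$ as $n\to\infty$. This class contains the unitarily invariant ensemble of Shub and Smale. We prove that, from almost any fixed starting point, the method converges to a root with probability tending to one. For these ensembles this answers Smale's question of how likely Newton's method is to succeed. Our main result is the joint limit law of the number of steps, divided by $n$, and of the root that is found. The proof rests on the pairing of zeros with critical points. Near each pair the Newton map is asymptotically conjugate to $w\mapsto w+w^2$, so an orbit moves through a dilute gas of identical scatterers with a universal capture cross-section.
\end{abstract}

\section{Introduction}
\noindent Newton's method for a complex polynomial $p$ is the iteration
\[z_{i+1}=N_p(z_i),\qquad N_p(z):=z-\frac{p(z)}{p'(z)}.\]
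We ask whether it finds a root, and how long it takes, when $p$ is random and its degree $n$ is large. The reason for asking in probabilistic form is that the method can fail on an open set of inputs. For $z^3-2z+2$ it has the attracting cycle $\{0,1\}$, and no other rational iteration removes the difficulty.
\begin{thm}[McMullen \cite{McM87}]
For $n\ge4$, there is no rational iteration, depending rationally on the coefficients of a degree $n$ polynomial, that converges to a root for an open dense set of polynomials and starting points.
\end{thm}
Smale \cite{S81,S85} proposed to study the probability that Newton's method converges and the number of steps it needs on a typical input. Good answers are known for algorithms that shorten the steps or select the starting points (see Section \ref{S:earlier}). For the original iteration from a single starting point it was not known, as far as we are aware, whether the probability of success tends to one. Theorem \ref{T:main} shows that it does for every Hermitian Gaussian ensemble, and determines the asymptotic law of the running time.

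\subsection{Definitions and Notation}\label{S:def}
Let $\phi$ be the potential, in the standard frame, of a smooth positive Hermitian metric on $\mathcal O(1)\to\C P^1$. Thus $\phi-\log(1+|z|^2)$ is smooth on the sphere and $\omega:=\pi^{-1}\phi_{z\bar z}\,dA$ is a positive area form there. Let $q_0,\dots,q_n$ be an orthonormal basis of the polynomials of degree at most $n$ in $L^2(e^{-n\phi}\omega)$. The \emph{Hermitian Gaussian polynomial} of degree $n$ is $p=\sum a_lq_l$, where the $a_l$ are independent standard complex Gaussians. The choice $\phi=\log(1+|z|^2)$ gives the $SU(2)$ polynomials, the ensemble used by Shub and Smale \cite{SS}.

Following Smale, call $z$ an \emph{approximate zero} if there is a zero $X$ of $p$ with
\[|N_p^i(z)-X|\le2^{1-2^i}|z-X|\qquad\text{for all }i\ge0.\]
Given $z_0$, let $T_n\in[0,\infty]$ be the first $i$ for which $z_i$ is an approximate zero, and let $X_n$ be the corresponding zero.

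We write $m(z):=n\phi_z(z)$, and $\Psi_t$ for the flow of $\dot z=-1/\phi_z(z)$. If $\phi_z(z_0)\neq0$, we put $\zeta(t):=\Psi_t(z_0)$ on its maximal interval $[0,t_*)$.

Finally, consider the Newton map of $ue^u$,
\begin{equation}\label{E:g}
g(u):=\frac{u^2}{1+u}=u-1+\frac1{1+u}.
\end{equation}
There is a unique meromorphic function $\Theta$ on $\C$, the inverse of the repelling Fatou coordinate of $g$ at $\infty$, such that
\begin{equation}\label{E:Theta}
\Theta(v-1)=g(\Theta(v)),\qquad \Theta(v)=v-\log v+o(1)\quad(v\to\infty,\ |\arg v|\le3\pi/4);
\end{equation}
see \cite{Mil,Shi}. Let $\cC$ be the set of $v$ for which $g^i(\Theta(v))\to0$, and define
\[\kappa:=\operatorname{area}\big(\cC\cap\{0<\Re v<1\}\big).\]
This is an absolute constant, and $0<\kappa<\infty$ by Lemma \ref{L:model}.

\subsection{Informal Discussion of Results}
Our starting point is the observation of Hanin \cite{Han} that $d/dz$, acting on a Hermitian Gaussian polynomial, is to leading order an operator of order zero wherever $d\phi\ne0$. It differs from the metric connection by multiplication by $m$, and this term dominates. Hanin used this to show that zeros and critical points come in pairs. In terms of the logarithmic derivative, $p'/p\approx m$ away from the zeros and
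\begin{equation}\label{E:pair}
\frac{p'}{p}(z)\approx m(X)+\frac1{z-X}
\end{equation}
near a zero $X$, so there is a critical point near $X-1/m(X)$.

The Newton step is $-p/p'$. Away from the zeros an orbit therefore follows $\zeta$, at $n$ steps per unit time. Near $X$, in the coordinate $u=m(X)(z-X)$, formula \eqref{E:pair} turns $N_p$ into $g$. The zero is the superattracting fixed point $u=0$ and its paired critical point is the pole $u=-1$. An orbit that meets the pair is either captured or sent on its way. The starting points that a given pair captures after a given number of steps have area about $\kappa/|m|^2$, and the zeros have density $n\phi_{z\bar z}/\pi$. This suggests the capture rate in \eqref{E:rate}. The work lies in showing that the orbit, which itself depends on $p$, meets the pairs at uniformly distributed impact parameters.

\subsection{Formal Statement of Results}
For $0\le t<t_*$ put
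\begin{equation}\label{E:rate}
\lambda(t):=\frac\kappa\pi\,\frac{\phi_{z\bar z}}{|\phi_z|^2}(\zeta(t)),\qquad \Lambda(t):=\int_0^t\lambda.
\end{equation}
By Lemma \ref{L:flow}, $t_*<\infty$ and $\Lambda(t)\to\infty$ as $t\uparrow t_*$. Let $\tau\in(0,t_*)$ be a random variable with $\Pb(\tau>t)=e^{-\Lambda(t)}$.

\begin{Thm}[Convergence and Running Time]\label{T:main}
Let $p$ be drawn from any Hermitian Gaussian ensemble, and fix $z_0\in\C$ with $\phi_z(z_0)\ne0$.\\
{\bf 1. Convergence.} The probability that Newton's method started at $z_0$ converges to a root tends to $1$ as $n\to\infty$.\\
{\bf 2. Limit Law.} The pair $(T_n/n,\,X_n)$ converges in distribution to $(\tau,\zeta(\tau))$.
\end{Thm}

\begin{corollary}[Area of the Basins]\label{C:area}
The expected spherical area of the set of starting points from which Newton's method does not converge to a root tends to $0$.
\end{corollary}

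\begin{corollary}[$SU(2)$ Polynomials]\label{C:SU2}
Let $\phi=\log(1+|z|^2)$, $z_0\ne0$ and $\gamma:=\kappa/2\pi$. Then
\[\Pb(T_n>tn)\to\left(\frac{1+|z_0|^2-e^{2t}}{|z_0|^2}\right)^{\gamma},\qquad 0<t<\tfrac12\log(1+|z_0|^2).\]
The limit of $X_n$ lies on the segment $[0,z_0]$, and with $F(a):=a^2/(1+a^2)$ we have $\Pb(|X_n|\le a)\to(F(a)/F(|z_0|))^\gamma$ for $0<a<|z_0|$.
\end{corollary}

\begin{remark}
For each $n\ge3$ the method fails with positive probability, so $\E T_n=\infty$. A statement about the distribution of $T_n$ is therefore the natural one. Theorem \ref{T:main} gives no rate of convergence.
\end{remark}

\begin{remark}
Part 1 depends on the ensemble. In \cite{S81}, $p$ is monic and its other coefficients are independent and uniform in the unit disc. Fix a small $a>0$. With probability bounded below as $n\to\infty$, the first four coefficients are so close to $(a^3,-a^2,0,\frac12)$ that $2a^{-3}p(az)=z^3-2z+2+O(a)$ on $|z|\le2$. The attracting cycle then persists, and the method fails on a fixed disc of starting points. So Corollary \ref{C:area} is false for that model.
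\end{remark}

\subsection{Damped Versus Undamped Steps}\label{S:earlier}
The average case bounds of Smale \cite{S81}, Shub and Smale \cite{SS}, and Kim, Martens and Sutherland \cite{KMS} concern damped or path-following algorithms, whose steps are short enough to track a continuous curve. The undamped iteration tracks no such curve past a critical point.

For the undamped iteration, Friedman gave lower bounds for the area of the basins \cite{F89} and, for random polynomials, of the set of approximate zeros \cite{F90}. Sutherland \cite{Sut}, Manning \cite{Man}, and Hubbard, Schleicher and Sutherland \cite{HSS} estimated the widths of the immediate basins near infinity. The last paper gives $O(n\log^2n)$ starting points that find all roots of every normalized polynomial. The closest results to ours are those of Schleicher \cite{Sch} and of Bilarev, Aspenberg and Schleicher \cite{BAS}. The latter prove that, for independent uniform roots in a disc, with high probability some $n$ points of such a set find all the roots in $O(n^2\log^4n)$ steps altogether. These theorems follow orbits inside immediate basins and do not say what happens to a prescribed starting point. We treat one orbit rather than all roots, and obtain both its success probability and the exact asymptotics of its cost.

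Pairing was first seen by Dennis and Hannay \cite{DH}. After \cite{Han}, the displacement $-1/m$ was established in several models \cite{Han2,KS,OW}; we prove the form of it that we need. Measuring a basin in the quotient by the dynamics is an idea from \cite{Sut,HSS}. The overall scheme is modelled on the low density limit of the Lorentz gas \cite{BBS}.

\subsection{Outline of Paper}
Section \ref{S:back} treats the flow $\Psi_t$ and the map $g$. Section \ref{S:kernel} collects kernel estimates and their consequences for $p$. In Section \ref{S:chain} we replace the Newton orbit by an adapted process and follow it between the zeros. Section \ref{S:scatter} analyzes one encounter with a pair. Sections \ref{S:proof} and \ref{S:cor} prove the results stated above.

\section{Background}\label{S:back}
\subsection{The Limiting Flow}
Along $\Psi_t$ we have $d\phi/dt=-2$.
\begin{Lem}\label{L:flow}
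We have $t_*<\infty$, and $\Lambda(t)\to\infty$ as $t\uparrow t_*$.
\end{Lem}
\begin{proof}
Let $\xi'=-\overline{\phi_z(\xi)}$ with $\xi(0)=z_0$. This curve stays in a compact sublevel set of $\phi$, exists for all $a\ge0$, and never reaches a critical point. With $t(a):=\int_0^a|\phi_z(\xi)|^2$ we have $\zeta(t(a))=\xi(a)$. Since $\phi$ is bounded below, $t(\infty)<\infty$. Hence $\phi_z(\xi(a))\to0$ along a sequence, and $t_*=t(\infty)$. Finally $\Lambda(t(a))=\frac\kappa\pi\int_0^a\phi_{z\bar z}(\xi)\ge ca$.
\end{proof}

\subsection{The Model Map}
The substitution $w=1/u$ conjugates $g$ to $w+w^2$. The Fatou set of $g$ consists of the basin of $0$ and the basin of the parabolic point $\infty$ \cite{Mil}. The Julia set contains $\infty$ and $-1$, and has area zero because $g$ is geometrically finite \cite{McM00}. Let $\cP$ be the preimage of the parabolic basin under $\Theta$. Then $\cC$ and $\cP$ are disjoint nonempty open sets, invariant under $v\mapsto v+1$, and their union has full measure.

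\begin{Lem}\label{L:model}
The set $\cC$ lies in a horizontal strip. For each $\eta>0$ there is a closed set $\cK\subset\cC\cup\cP$, invariant under $v\mapsto v+1$, whose complement has area at most $\eta$ per period, and such that $\cK\cap\cC$ is at positive distance from the lines $\Re v\in\mathbb Z$. There are constants $c,C,C_0>0$, depending on $\cK$, with the following properties.
\begin{enumerate}
\item If $v\in\cK\cap\cP$, or if $v\in\cK\cap\cC$ and $\Re v\ge-C_0-1$, then
\[|\Theta(v)-v|\le C\log(2+|v|),\qquad|1+\Theta(v)|\ge c(1+|v|).\]
\item If $v\in\cK\cap\cC$ and $\Re v\le-C_0$, then $|\Theta(v)|\le1/10$.
\end{enumerate}
\end{Lem}
\begin{proof}
For large $B$, on the sector $\Sigma=\{|\arg(-u-B)|<3\pi/4\}$ we have $|g(u)-u+1|\le2/|u|$. So $\Sigma$ is invariant, lies in the parabolic basin, and $|g^i(u)-(u-i)|\le C\log(2+i)$ on it. By \eqref{E:Theta}, $\Theta(v)\in\Sigma$ if $0\le\Re v\le1$ and $|\Im v|\ge B_0$, for some $B_0$. Thus $\{|\Im v|\ge B_0\}\subset\cP$.

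Choose a compact subset of $(\cC\cup\cP)\cap\{0<\Re v<1,\ |\Im v|<B_0\}$ that misses area at most $\eta$. Let $\cK$ be the union of its integer translates with $\{|\Im v|\ge B_0\}$. On the compact set, the functions $g^i\circ\Theta$ avoid $-1$ and $\infty$, and after boundedly many steps take values in $\Sigma$ or in the invariant disc $|u|\le1/10$. This gives the estimates for $\Re v\le1$. For $\Re v\ge1$ they follow from \eqref{E:Theta} and compactness.
\end{proof}

\section{Szeg\H o Kernels}\label{S:kernel}
\subsection{Kernel Estimates}
Let $\Pi(z,w):=\sum q_l(z)\overline{q_l(w)}$ be the covariance of $p$, and put $\sigma(z):=\Pi(z,z)^{1/2}$. We use three published facts:
\begin{align}
&\sigma(z)^2e^{-n\phi(z)}/n=1+O(1/n)\quad\text{in }C^2,\label{K1}\\
&|\Pi(z,w)|\le Cn\,e^{n(\phi(z)+\phi(w))/2}\,e^{-c\sqrt n\,\operatorname{dist}(z,w)},\label{K2}\\
&1-\frac{|\Pi(z,w)|^2}{\sigma(z)^2\sigma(w)^2}\ge c\min(1,n|z-w|^2).\label{K3}
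\end{align}
The first and third are uniform on compact subsets of $\C$, and the second is global, with the spherical distance. Estimate \eqref{K1} is from \cite{Zel}, and \eqref{K2} is from \cite{MM}. Estimate \eqref{K3} follows from \cite[Propositions 2.6 and 2.7]{SZ}. For $SU(2)$ polynomials $\Pi=(n+1)(1+z\bar w)^n$, and all three are elementary.

\subsection{Scales and Filtration}
Fix $t<t'<t_*$ and a compact neighborhood $\cZ$ of $\zeta([0,t'])$ on which $\phi_z\ne0$. Then $|m|\asymp n$ on $\cZ$. All times $i,j,l$ below are integers in $[0,t'n]$. We take $n$ large, and all estimates are uniform in these times. Put $\nu:=n^{1/1000}$ and
\[H:=\nu^4,\qquad M:=\lceil\nu^5\sqrt n\,\rceil,\qquad D:=\nu^6,\qquad r:=\nu^{-20},\qquad\rho:=\lceil\nu^{27}\rceil.\]
Define the clock $s(z):=\frac n2(\phi(z_0)-\phi(z))$, so that $s(\Psi_{i/n}(z))=s(z)+i$. We realize $p$ as
\[p(z)=\int\Pi(z,y)e^{-n\phi(y)/2}\,W(dy),\]
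where $W$ is complex white noise with respect to $\omega$. Let $p_i$ be the same integral over $U_i:=\{s\le i+M/2\}$, and let $\cF_i$ be generated by $W$ on $U_i$. The polynomial $p-p_i$ is independent of $\cF_i$.

\subsection{Regularity of $p$}
Write $R:=p'/p$. For a polynomial $f$ and a point $w$ put $f_w(z):=f(z)e^{-m(w)(z-w)}/\sigma(w)$. By \eqref{K1} and Taylor's formula,
\begin{equation}\label{E:gauge}
|f_w(z)|\asymp|f(z)|/\sigma(z)\qquad\text{for }|z-w|\le20/\sqrt n.
\end{equation}

\begin{Lem}\label{L:reg}
There is an event $\cG_0$ of probability $1-O(n^{-10})$ on which the following hold.
\begin{enumerate}
\item[(a)] $|p|\le\sigma\log n$ on a fixed neighborhood of $\cZ$.
\item[(b)] Each $z\in\cZ$ has at most $C\log n$ zeros $X$ within distance $n^{-1/2}$. With sums and products taken over these zeros,
\[R(z)=m(z)+\sum\frac1{z-X}+O(\sqrt n\log n),\qquad R'(z)=-\sum\frac1{(z-X)^2}+O(n\log n),\]
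and $|p(z)|\ge n^{-C}\sigma(z)\prod(\sqrt n\,|z-X|)$.
\item[(c)] $|p-p_i|+|(p-p_i)'|\le e^{-c\nu^5}\sigma$ on $\cZ\cap\{s\le i+M/4\}$, and $|p_i|+|p_i'|\le e^{-c\nu^5}\sigma$ on $\cZ\cap\{s\ge i+3M/4\}$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $f$ be a centered Gaussian polynomial with $\E|f|^2\le a^2\sigma^2$ on the disc in \eqref{E:gauge}. The sub-mean value inequality gives $\E\sup|f_w|^{2l}\le l!\,(Ca^2)^l$, where the supremum is over $|z-w|\le18/\sqrt n$. Take $l=\lfloor\log n\rfloor$ in Markov's inequality. Then $|f|\le a\sigma\log n$ on this disc, except with probability smaller than any power of $n$. A union bound over a grid of mesh $n^{-1/2}$ gives (a).

By \eqref{K2}, the noise on a set $U$ contributes to $p(z)$ a variance
\begin{equation}\label{E:tail}
\int_U|\Pi(z,y)|^2e^{-n\phi(y)}\omega(y)\le Cn\,\sigma(z)^2e^{-c\sqrt n\operatorname{dist}(z,U)}.
\end{equation}
In both cases of (c) the distance is at least $cM/n\ge c\nu^5/\sqrt n$. So (c) follows from the same bound and Cauchy's estimate.

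With probability $1-O(n^{-10})$ we have $|p(w)|\ge n^{-6}\sigma(w)$ at every grid point $w$. By (a) and Jensen's formula, there are then $O(\log n)$ zeros within $8/\sqrt n$ of $w$. Divide $p_w$ by the product of $\sqrt n(z-X)$ over these zeros. The quotient is at most $C\log n$ on the circle of radius $16/\sqrt n$, at least $n^{-C}$ at $w$, and zero-free within $8/\sqrt n$ of $w$. By the Borel--Carath\'eodory inequality, a branch of its logarithm is $O(\log n)$ within $4/\sqrt n$ of $w$. Cauchy's estimates now give (b).
\end{proof}

By (a), \eqref{E:gauge} and Schwarz's lemma, on $\cG_0$ we have, for $z\in\cZ$ and $d>0$,
\begin{equation}\label{E:small}
\text{if $p$ has a zero within $d/n$ of $z$, then }|p(z)|\le Cd\,n^{-1/2}\sigma(z)\log n.
\end{equation}
Call $z\in\cZ$ \emph{stable at time $i$} if $s(z)\le i+M/4$ and $|p'(z)|\ge e^{-\log^3n}\sigma(z)$. On $\cG_0$, such a point satisfies
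\begin{equation}\label{E:stable}
\begin{gathered}
|N_{p_i}(z)-N_p(z)|\le e^{-c\nu^5},\\
|N_p(z')-N_p(z)|\le\big(|N_p'(z)|+1/n\big)|z'-z|\qquad\text{for }|z'-z|\le e^{-\nu}.
\end{gathered}
\end{equation}
The first bound follows from (a) and (c). For the second, the first three derivatives of $p$ are at most $n^C\sigma(z)$ near $z$, so $|N_p''|\le e^{C\log^3n}$ within $e^{-\nu}$ of $z$.

\section{An Adapted Orbit}\label{S:chain}
\noindent We will analyze the \emph{chain}
\[y_0:=z_0,\qquad y_{i+1}:=N_{p_i}(y_i),\]
and compare it with the true orbit only at the end. Its advantage is that $y_i$ is $\cF_i$-measurable. So is the event
\[A_i:=\big\{|y_l-\zeta(l/n)|\le\nu^2/\sqrt n\text{ for all }l\le i\big\},\]
on which $s(y_i)=i+o(M)$. We say that the chain is \emph{on course up to time $l$} if
\begin{equation}\label{E:course}
|y_{i'}-\Psi_{(i'-i)/n}(y_i)|\le D/n\qquad\text{whenever }i\le i'\le\min(l,i+3M).
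\end{equation}
This implies $A_l$. Indeed, the flow is Lipschitz near $\zeta$, and adding the errors over $O(n/M)$ windows gives $O(\nu/\sqrt n)$.

Call step $i$ \emph{free} if $A_i$ holds and $y_i$ is at distance at least $H/n$ from every zero of $p$.

\begin{Lem}[Free Flight]\label{L:free}
Assume $\cG_0$. If step $i$ is free and the nearest zero is at distance $d/n$ from $y_i$, then $y_i$ is stable at time $i$ and
\begin{equation}\label{E:freeder}
|N_p'(y_i)-1|\le C(d^{-2}+n^{-1})\log n.
\end{equation}
If the steps $i,\dots,i'-1$ are free and $i'-i\le3M$, then $|y_{i'}-\Psi_{(i'-i)/n}(y_i)|\le C\nu^5\log^2n/n$.
\end{Lem}
\begin{proof}
By Lemma \ref{L:reg}(b), $R(y_i)=m(y_i)(1+o(1))$ and $|p(y_i)|\ge e^{-C\log^2n}\sigma(y_i)$. This gives stability, and \eqref{E:freeder} follows from $N_p'=1+R'/R^2$. With \eqref{E:stable} we also get
\[|y_{i+1}-\Psi_{1/n}(y_i)|\le\frac C{n^2}\Big(\sqrt n\log n+\sum_{|X-y_i|\le n^{-1/2}}\frac1{|y_i-X|}\Big).\]
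In particular the clock $s$ advances by $1+o(1)$ at each free step. Since $n|y_i-X|\ge\max(H,c|s(y_i)-s(X)|)$, each zero contributes $O(n^{-1}\log n)$ to the sum of these errors. The path has length $O(M/n)$, so $O(\nu^5\log n)$ zeros contribute. The remaining terms add up to $O(\nu^5\log n/n)$.
\end{proof}

\section{Scattering by a Zero and its Critical Point}\label{S:scatter}
\noindent Fix $j\ge2M$ and work on $A_{j-2M}$. The predicted path and its endpoint are
\[w_j(i):=\Psi_{(i-j+2M)/n}(y_{j-2M}),\qquad x=x_j:=w_j(j).\]
Let $\cT_j$ be the $r/\sqrt n$-neighborhood of the arc $w_j([j-M,j])$, and let $\cT_j'$ be its $r/(2\sqrt n)$-neighborhood. These tubes are simply connected and $\cF_{j-2M}$-measurable. Let $d_j$ be $n$ times the distance from $x_j$ to the nearest zero. We set $d_j=\infty$ off $A_{j-2M}$. For $j<2M$ we define $d_j$ using $x_j:=\zeta(j/n)$.

\subsection{Conditioning on a Zero}
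Let $\Pi^*$ be the covariance of $p-p_{j-M}$, and put
\[k(z):=\frac{\Pi^*(z,x)}{\Pi^*(x,x)^{1/2}},\qquad p^\circ:=p-\frac{p(x)}{k(x)}\,k.\]
Then $p^\circ(x)=0$ and $|k|\le\sigma$. By \eqref{E:tail}, $\Pi^*(z,w)=\Pi(z,w)+O(e^{-c\nu^5})\sigma(z)\sigma(w)$ for $z,w$ within $n^{-1/2}$ of $x$. In particular $k(x)\sim\sigma(x)$.

Let $\cH_j$ be generated by $\cF_{j-M}$ and $p^\circ$. Gaussian regression applied to $p-p_{j-M}$ shows that
\begin{equation}\label{E:cond}
\text{given $\cH_j$, $p(x)$ is complex Gaussian with mean $p_{j-M}(x)$ and variance $k(x)^2$.}
\end{equation}
Together with \eqref{E:small}, this gives
\begin{equation}\label{E:near}
\Pb\big(\cG_0\cap\{d_j\le d\}\mid\cH_j\big)\le Cd^2\log^2n/n.
\end{equation}
For $j<2M$ the same bound holds without conditioning.

Let $E_j\in\cH_j$ be the event that $A_{j-2M}$ holds, that $|p^\circ|\le3\sigma\log n$ on the neighborhood in Lemma \ref{L:reg}(a), and that
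\[Y(z):=\frac{|p^\circ(z)|}{\sigma(z)\min(1,\sqrt n\,|z-x|)}\ge r\qquad\text{on }\cT_j.\]

\begin{Lem}\label{L:tube}
We have $\Pb(A_{j-2M}\setminus E_j)\le C\nu^{-15}\log^2n$. On $E_j$, the function $f^\circ:=p^\circ/(z-x)$ has no zeros in $\cT_j$, and $L:=\log(f^\circ/f^\circ(x))$ satisfies
\begin{equation}\label{E:L}
L'=m+O(\nu^{20}\sqrt n\log n),\qquad L''=O(\nu^{40}n\log n)\qquad\text{on }\cT_j'.
\end{equation}
\end{Lem}
\begin{proof}
The upper bound in $E_j$ holds on $\cG_0$; assume it. On the disc of radius $n^{-1/2}$ about any $w\in\cT_j$, the function $Y$ is comparable to the modulus of a holomorphic function bounded by $C\log n$. This function is $p^\circ_x(z)/(\sqrt n(z-x))$ if $|w-x|\le3/\sqrt n$, and $p^\circ_w$ otherwise. Hence $Y(w)\ge C_1r\log n$ implies $Y\ge r$ within $3r/\sqrt n$ of $w$, if $C_1$ is large. It suffices to check the former inequality at $O(\nu^5/r)$ points $w$ of the arc, all at distance at least $r/\sqrt n$ from $x$.

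Given $\cF_{j-2M}$, the variable $p^\circ(w)$ is Gaussian and equals $p(w)$ minus a known multiple of $p(x)$. The tube is at distance at least $cM/n$ from $U_{j-2M}$. So, by \eqref{E:tail} and \eqref{K3}, the conditional variance is at least $c\,\sigma(w)^2\min(1,n|w-x|^2)$. Whatever the conditional mean, $Y(w)<C_1r\log n$ has probability $O(r^2\log^2n)$. The union bound gives $O(\nu^5r\log^2n)$, as claimed.

On $E_j$ the holomorphic functions above have modulus between $cr$ and $C\log n$ in $\cT_j$. Cauchy's estimates for their logarithms, on discs of radius $r/(2\sqrt n)$, give \eqref{E:L}.
\end{proof}

\subsection{The Impact Parameter}
Let $B_j\in\cF_{j-M}$ be the event that $A_{j-2M}$ holds and
\[|y_{j-M}-w_j(j-M)|\le D/n,\qquad|p_{j-M}(x)|+|p_{j-M}'(x)|\le e^{-\nu^4}\sigma(x).\]
Put $\Omega_j:=B_j\cap E_j$. On $\Omega_j$ we define the \emph{impact parameter} $v_j:=\Xi+\beta$, where
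\[\Xi:=L(y_{j-M})+\log\big(m(x)(y_{j-M}-x)\big)-M,\qquad\beta:=\frac{m(x)p(x)}{(p^\circ)'(x)}.\]
The logarithm is the principal one; its argument is $M(1+o(1))$. The variable $\Xi$ is $\cH_j$-measurable. The integral of $m\,dz$ along the arc from $x$ back to $w_j(j-M)$ is exactly $M$. So \eqref{E:L} gives
\begin{equation}\label{E:Xi}
|\Xi|\le C\nu^{25}\log n.
\end{equation}

\begin{Lem}[Uniform Distribution]\label{L:law}
Uniformly over Borel sets $V\subset\{|v|\le\nu^{26}\}$,
\[\Pb(\Omega_j,\ v_j\in V)=\frac{\operatorname{area}(V)}{\kappa}\cdot\frac{\lambda(j/n)}n\,\big(\Pb(B_j)+o(1)\big).\]
\end{Lem}
\begin{proof}
On $E_j$ we have $r\sqrt n\le|(p^\circ)'(x)|/\sigma(x)\le C\sqrt n\log n$. By \eqref{E:cond} and \eqref{E:Xi}, on $\Omega_j$ the law of $v_j$ given $\cH_j$ is Gaussian, with mean $O(\nu^{26})$ and variance
\[\frac{|m(x)|^2k(x)^2}{|(p^\circ)'(x)|^2}\ge\frac{cn}{\log^2n}.\]
Its density is therefore asymptotically constant on $V$. As $x=\zeta(j/n)+o(1)$, the probability equals
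\[(1+o(1))\,\frac{\operatorname{area}(V)}{\pi n^2|\phi_z(\zeta(j/n))|^2}\ \E\Big[1_{\Omega_j}\frac{|(p^\circ)'(x)|^2}{\sigma(x)^2}\Big].\]
Now $(p^\circ)'(x)=p'(x)-p(x)k'(x)/k(x)$, with $k'(x)/k(x)=O(n)$. On $B_j$, the contribution of $p_{j-M}$ to this expression is $o(\sigma(x))$. Given $\cF_{j-M}$, the contribution of $p-p_{j-M}$ is a centered Gaussian with variance
\[\Pi^*(x,x)\,\partial_x\partial_{\bar x}\log\Pi^*(x,x)=\sigma(x)^2\big(n\phi_{z\bar z}(x)+O(1)\big),\]
by \eqref{K1}. Since $\Pb(B_j\setminus E_j)=o(1)$, the Cauchy--Schwarz inequality shows that the expectation is $n\phi_{z\bar z}(\zeta(j/n))\,(\Pb(B_j)+o(1))$.
\end{proof}

\subsection{Approaching the Pair}
The next lemma makes \eqref{E:pair} precise and shows that $v_j$ is the Fatou coordinate of the incoming chain.

\begin{Lem}\label{L:approach}
Assume $\cG_0\cap\Omega_j$, and that $|v_j|\le\nu^{26}$ or $d_j\le\nu^7$. Then $p$ has exactly one zero $X$ in $\cT_j$, and $|X-x|\le C\nu^{26}/n$. Put $u=m(X)(z-X)$ and $u_i=m(X)(y_i-X)$.
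\begin{enumerate}
\item On $|u|\le3\rho$, the map $N_p$ is $u\mapsto u-u/(1+u+ue(u))$, where $e$ is holomorphic and $|e|+|e'|\le C\nu^{20}n^{-1/2}\log n$. Also $|p'|\ge\sigma|1+u+ue|/n$ there.
\item For $j-M\le i\le j-\rho/2$, the point $y_i$ is at distance at least $c\rho/n$ from every zero.
\item For $\rho/2\le j-i\le2\rho$, we have $u_i+\log u_i=v_j+j-i+o(1)$. Equivalently, $u_i=\Theta(v_j+j-i)+o(1)$.
\end{enumerate}
\end{Lem}
\begin{proof}
By \eqref{E:gauge}, $k(z)/k(x)=e^{m(x)(z-x)}(1+O(\sqrt n|z-x|))$ near $x$. Together with \eqref{E:L} this gives, for $|z-x|\le\rho/n$,
\[\frac{m(x)\,p(z)}{(p^\circ)'(x)\,e^{m(x)(z-x)}}=m(x)(z-x)+\beta+O\big((\rho+|\beta|)\,\nu^{47}n^{-1/2}\log n\big).\]
If $d_j\le\nu^7$, it follows that $\beta=O(\nu^7)$. So under either hypothesis $|\beta|\le2\nu^{26}$, by \eqref{E:Xi}. Rouch\'e's theorem then gives a zero $X$ with
\begin{equation}\label{E:X}
m(x)(X-x)=-\beta+o(1).
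\end{equation}
Moreover $|p(x)/k(x)|\le C\nu^{26}n^{-1/2}\log n$. On the part of $\cT_j$ where $|z-x|\ge r/(2\sqrt n)$ we get
\[|p/p^\circ-1|\le C\nu^{26}n^{-1/2}r^{-2}\log n=o(1).\]
By Rouch\'e's theorem, $X$ is the only zero in $\cT_j$. Put $f:=p/(z-X)$. Then $f/f^\circ=1+o(1)$ on this part of the tube, and on all of $\cT_j$ by the maximum principle. Hence $\log f$ also satisfies \eqref{E:L}, that is,
\begin{equation}\label{E:R}
R=m+\frac1{z-X}+O(\nu^{20}\sqrt n\log n),\qquad R'=-\frac1{(z-X)^2}+O(\nu^{40}n\log n)
\end{equation}
on $\cT_j'$. Define $e$ by $R=m(X)(1+1/u+e)$, so that $p'=f\cdot(1+u+ue)$. Since $|f|\ge cr\sigma$ on $\cT_j$, part 1 follows.

We next show by induction that $|y_i-w_j(i)|\le\nu^{26}/n$ for $j-M\le i\le j-\rho/2$. While this holds, $y_i\in\cT_j'$ and $|y_i-X|\ge c(j-i)/n$, and $y_i$ is stable at time $i$. By \eqref{E:R} and \eqref{E:stable}, the step differs from that of the flow by
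\[O\Big(\nu^{20}n^{-3/2}\log n+\frac1{n(j-i)}\Big).\]
These errors and the initial error $D/n$ add up to $O(\nu^{25}\log n/n)$. This closes the induction and proves part 2.

Integrating $R$ along each of these steps, and using \eqref{E:R}, gives
\[\log p(y_{i+1})-\log p(y_i)=-1+O\big((j-i)^{-2}+\nu^{40}n^{-1}\log n\big).\]
The errors add up to $o(1)$. Since $\log f=\log f^\circ+o(1)$, we obtain
\[L(y_i)+\log\big(m(x)(y_i-X)\big)=\Xi+j-i+o(1).\]
For $j-i\le2\rho$, \eqref{E:L} and \eqref{E:X} give $L(y_i)=m(x)(y_i-x)+o(1)=u_i-\beta+o(1)$. This is part 3; the second form follows from \eqref{E:Theta}.
\end{proof}

\subsection{Passage and Capture}
Fix $\eta$ and $\cK$ as in Lemma \ref{L:model}. Constants may now depend on $\cK$ unless we say otherwise. Put
\[Q:=\{-1\le\Re v\le2,\ |\Im v|\le H\log n\},\qquad C_j:=\Omega_j\cap\{v_j\in\cK\cap\cC,\ 0<\Re v_j<1\}.\]

\begin{Lem}\label{L:scatter}
Assume $\cG_0\cap\Omega_j$ and $v_j\in Q\cap\cK$.\\
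{\bf 1. Passage.} If $v_j\in\cP$, then $u_i=v_j+j-i+O(\log n)$ for $|i-j|\le\rho$.\\
{\bf 2. Capture.} If $v_j\in\cC$, the same holds from time $j-\rho$ until a time $j+O(1)$, after which $|u_i|\le1/8$ at all times. Every point with $|u|\le1/4$ is an approximate zero for $X$.

In both cases, over the times just described, $y_i$ is stable at time $i$ and $\sum\log^+|N_p'(y_i)|\le C$. Moreover, on $\cG_0$ at most one of the events $C_j$ occurs.
\end{Lem}
\begin{proof}
Put $\theta_i:=\Theta(v_j+j-i)$, which is an orbit of $g$. Let $i$ run from $j-\rho$ to $j+\rho$ in the first case. In the second case, stop at the first $i$ with $\Re v_j+j-i\le-C_0$. By Lemma \ref{L:model}, $|1+\theta_i|\ge c$ and $\sum|1+\theta_i|^{-2}\le C$.

Where $|1+u|\ge c/2$ and $|u|\le3\rho$, the map in Lemma \ref{L:approach}(1) and its derivative differ from $g$ and $g'=1-(1+u)^{-2}$ by $O(\nu^{20}n^{-1/2}\log n)$. Such points are stable. So, as long as $|u_i-\theta_i|\le c/2$,
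\[|u_{i+1}-\theta_{i+1}|\le\Big(1+\frac C{|1+\theta_i|^2}\Big)|u_i-\theta_i|+C\nu^{20}n^{-1/2}\log n.\]
The initial error is $o(1)$ by Lemma \ref{L:approach}(3), and there are $O(\rho)$ steps. Thus $u_i=\theta_i+o(1)$ throughout. With Lemma \ref{L:model} this gives the formula for $u_i$ and the bound on the derivatives.

In the second case we arrive at $|u_i|\le1/8$. On $|u|\le1/4$ the Newton map is $u^2(1+e)/(1+u+ue)$, of modulus at most $2|u|^2$. So these points are approximate zeros. On $|u|\le1/8$ the derivative is at most $1$ in modulus, the points are stable at all later times, and by \eqref{E:stable} the chain never leaves.

Suppose $C_j$ and $C_{j'}$ both occur, with $j<j'$. The chain is eventually trapped at both of the corresponding zeros, so they coincide. By $C_{j'}$ we have $u_{j'-\rho}=\rho+O(\log n)$, and then $C_j$ forces $j'-j=O(\log n)$. Lemma \ref{L:approach}(3), applied to $j$ and $j'$, gives $v_{j'}=v_j-(j'-j)+o(1)$. This is impossible, because both real parts lie in a fixed compact subset of $(0,1)$.
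\end{proof}

\section{The Limit Law: Proof of Theorem \ref{T:main}}\label{S:proof}
\subsection{A Good Event}
Let $\chi(d):=H^{-2}$ for $d\le2D$ and $\chi(d):=d^{-2}$ for $d>2D$. Let $\cG$ be the event that $\cG_0$ holds and
\begin{enumerate}
\item[(i)] $d_j>\nu^7$ for all $j\le3M$;
\item[(ii)] $E_j$ holds for every $j\ge2M$ with $d_j\le\nu^7$;
\item[(iii)] $v_j\in\cK$ whenever $\Omega_j$ holds and $v_j\in Q$;
\item[(iv)] there are at most $\nu^{9/2}$ indices $j$ for which $\Omega_j$ holds and $v_j\in Q$;
\item[(v)] $\sum_j\chi(d_j)\le\nu^{9/2}$.
\end{enumerate}
We bound the probability that each condition fails on $\cG_0$. By \eqref{E:near}, for (i) it is $O(M\nu^{14}\log^2n/n)$. By \eqref{E:near} and Lemma \ref{L:tube}, for (ii) it is $O(\nu^{14-15}\log^4n)$. By Lemma \ref{L:law}, for (iii) it is $O(\eta)$, and the count in (iv) has expectation $O(\nu^4\log n)$. By \eqref{E:near} and a dyadic decomposition, the sum in (v) has expectation $O((D^2/H^2+\log n)\log^2n)=O(\nu^4\log^2n)$ on $\cG_0$. Therefore
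\begin{equation}\label{E:good}
\Pb(\cG^c)\le C\eta+o(1),\qquad\text{with $C$ independent of $\cK$.}
\end{equation}

\subsection{The History of the Chain}
Assume $\cG$. We claim that, up to time $tn+M$, the chain is on course and consists of free stretches and of passages as in Lemma \ref{L:scatter}, unless and until it is captured through an event $C_j$. We claim also that successive passages are at least $M/2$ steps apart.

We argue by induction on time. A window of $3M$ steps meets a bounded number of free stretches and passages. A free stretch departs from the flow by $O(\nu^5\log^2n/n)$, by Lemma \ref{L:free}. Any part of a passage departs from it by $O(\log n/n)$, by Lemma \ref{L:scatter}. So \eqref{E:course} persists as long as the description does.

Let $l$ be the first step after the latest passage that is not free, or the first such step altogether if there has been no passage. The chain is on course up to time $l$, so some zero $X$ lies within $H/n$ of $y_l$. Then $d_l\le D+H\le\nu^7$. By (i), $l>3M$. The event $E_l$ holds by (ii), and $B_l$ holds by \eqref{E:course} and Lemma \ref{L:reg}(c). So Lemma \ref{L:approach} applies at $l$.

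The previous passage, if there was one, contained a step that was not free, within $O(H)$ steps of its midpoint and hence before time $l-\rho/2$. By Lemma \ref{L:approach}(2), that step came before time $l-M$. So the previous passage ended before time $l-M+2\rho$, and the steps from $l-2\rho$ to $l-1$ are free.

During the last $\rho$ of these steps $|u_i|\ge cH$. Lemma \ref{L:approach}(1) gives $u_{i+1}=u_i-1+O(1/|u_i|)+O(n^{-1/3})$, and these errors add up to $O(\log n)$. Since $u_l=O(H)$, we get $u_{l-\rho}=\rho+O(H)$. Hence $v_l=O(H)$, by Lemma \ref{L:approach}(3).

Put $j:=l+\lfloor\Re v_l\rfloor=l+O(H)$. By \eqref{E:course}, the event $B_j$ holds and $|x_j-X|\le(D+CH)/n$. So $\Omega_j$ holds by (ii), and Lemma \ref{L:approach} applies at $j$ with the same zero. Comparing part 3 of that lemma at $j$ and at $l$ gives
\[v_j=v_l-\lfloor\Re v_l\rfloor+o(1).\]
Thus $v_j\in Q$, and $v_j\in\cK$ by (iii). If $v_j\in\cP$, the interval $[j-\rho,j+\rho]$ is a passage containing $l$, and the induction continues. If $v_j\in\cC$, then $0<\Re v_j<1$, because $\cK\cap\cC$ keeps away from the lines $\Re v\in\mathbb Z$. So $C_j$ occurs. This proves the claim.

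\subsection{The Survival Probability}
Let $J$ be the first $j$ for which $C_j$ occurs, with $J=\infty$ if there is none, and put $S_i:=\Pb(J>i)$. On $\cG_0$, the chain is trapped from time $J+O(1)$ on, so $A_{J+M}$ fails. On $\cG$, it is on course up to time $\min(J-\rho,tn+M)$. Hence, on $\cG$ and for $2M\le j\le tn$, the event $B_j$ holds if $J>j$ and fails if $J\le j-3M$. That is,
\[S_j-\Pb(\cG^c)\le\Pb(B_j)\le S_{j-3M}+\Pb(\cG^c).\]
As $S$ is monotone, $\sum_j(S_{j-3M}-S_j)\le3M=o(n)$.

The events $C_j$ are disjoint on $\cG_0$, and the set that defines them has area between $\kappa-\eta$ and $\kappa$. So Lemma \ref{L:law} and \eqref{E:good} give, for $i\le tn$,
\[1-S_i=\sum_{j\le i}\Pb(C_j)+o(1)=\frac1n\sum_{j\le i}\lambda(j/n)S_j+O(\eta)+o(1).\]
By Gronwall's inequality,
\begin{equation}\label{E:S}
S_i=e^{-\Lambda(i/n)}+O(\eta)+o(1)\qquad(i\le tn),
\end{equation}
where the constant in $O(\eta)$ does not depend on $\cK$.

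\subsection{The True Orbit}
Assume $\cG$, and consider the times $i\le tn$, together with all later times if $J\le tn$. At each of them $y_i$ is stable. At a free step $|y_i-x_i|\le D/n$, so the nearest zero is at distance at least $\max(H,d_i-D)/n$ from $y_i$. By \eqref{E:freeder} and (v), the free steps contribute $O(\nu^{9/2}\log n)$ to $\sum\log^+|N_p'(y_i)|$. By Lemma \ref{L:scatter} and (iv), all other steps contribute $O(\nu^{9/2})$. As long as $|z_i-y_i|\le e^{-\nu}$, estimate \eqref{E:stable} gives
\[|z_{i+1}-y_{i+1}|\le\big(|N_p'(y_i)|+1/n\big)|z_i-y_i|+e^{-c\nu^5}.\]
By induction,
\[|z_i-y_i|\le Cn\exp\big(C\nu^{9/2}\log n-c\nu^5\big)\le e^{-\nu}\]
at all these times.

If $J\le tn$, the true orbit therefore enters $|u|\le1/4$ by time $J+O(1)$. So $T_n\le J+O(1)$ and $X_n=\zeta(J/n)+o(1)$.

In the other direction, suppose that $z_i$ is an approximate zero for $X$, with $i+M\le\min(J-\rho,tn)$. Then $|z_i-X|\le2|z_{i+1}-z_i|\le C$, so $z_{i+\lfloor M/2\rfloor}$ and $z_{i+M}$ are both within $1/n$ of $X$. But they are at least $cM/n$ apart, since the chain is on course. This contradiction shows that $T_n\ge\min(J,tn)-2M$.

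Now combine these bounds with \eqref{E:good} and \eqref{E:S}. Let $n\to\infty$ and then $\eta\to0$. For every $a<t$ we obtain $\Pb(T_n>an)\to e^{-\Lambda(a)}$, and on $\{T_n\le an\}$ we obtain $X_n-\zeta(T_n/n)\to0$ in probability. Finally let $a,t\uparrow t_*$. Since $\Lambda(a)\to\infty$ by Lemma \ref{L:flow}, both parts of Theorem \ref{T:main} follow.\qed

\section{Basins and $SU(2)$ Polynomials: Proof of Corollaries \ref{C:area} and \ref{C:SU2}}\label{S:cor}
\noindent The derivative of a $C^1$ function vanishes almost everywhere on its zero set. Since $\partial_{\bar z}\phi_z>0$, the set $\{\phi_z=0\}$ has area zero. Theorem \ref{T:main} thus applies to almost every $z_0$, and Corollary \ref{C:area} follows from Fubini's theorem and dominated convergence.

For $SU(2)$ polynomials $\phi_z=\bar z/(1+|z|^2)$. So $\zeta$ moves along the segment from $z_0$ to $0$, with $1+|\zeta(t)|^2=(1+|z_0|^2)e^{-2t}$. Moreover $\lambda=\kappa/(\pi|\zeta|^2)$. Integrating gives
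\[e^{-\Lambda(t)}=\left(\frac{1+|z_0|^2-e^{2t}}{|z_0|^2}\right)^{\kappa/2\pi}=\left(\frac{F(|\zeta(t)|)}{F(|z_0|)}\right)^{\gamma},\]
which proves Corollary \ref{C:SU2}.\qed

\end{document}
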